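\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FG}{\operatorname{FG}}
\newcommand{\SFG}{\operatorname{SFG}}
\newcommand{\EPR}{\operatorname{EPR}}
\newcommand{\EPH}{\operatorname{EPH}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\spf}{\operatorname{spf}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\Lm}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\sg}{\sigma}
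\newcommand{\ot}{\otimes}
\newcommand{\otL}{\otimes^{L}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{Realising all formal groups of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a formal group over an arbitrary ring is realised,
functorially, by an even periodic multiplicative homology theory,
provided that its height at each point of characteristic $p$ is at most
$2p-9$. No flatness, regularity or finiteness is required. The main new
ingredient is a construction of products by descent from perfect
valuation rings.
\end{abstract}

\maketitle

\section{Introduction}

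We write $\FG$ for the category of pairs $(G,S)$, where $S$ is an affine
scheme and $G$ is a one-dimensional commutative formal group over $S$
that admits a coordinate. The morphisms are the pullback squares. A
homology theory $h$ on spectra is \emph{even periodic} if it has a
commutative, associative and unital product, $h_1=0$, and $h_2$ contains
a unit. Such theories form a category $\EPH$. Ring objects with the same
properties in the homotopy category of spectra form a category $\EPR$.
By Adams's representability theorem~\cite{Ad}, the two categories differ
only in that phantom maps are ignored in $\EPH$. Each has a contravariant
functor to $\FG$, given by
\[ \Gamma(h)=\bigl(\spf\varprojlim h^0\CP^j,\ \spec h_0\bigr). \]

The realisation problem asks for a section of $\Gamma$ over as much of
$\FG$ as possible; see~\cite{St03} and~\cite[Section 6]{Law}. There are
two classical methods. Landweber's theorem~\cite{La,HS99} applies when
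$S$ is flat over the moduli stack of formal groups. Baas--Sullivan
theory, in the form given in~\cite{EKMM,St99}, applies to localised
quotients of the Lazard ring by regular sequences, and to free extensions
of these. Strickland~\cite{St03} showed that, away from $2$, the second
method gives a functor on a category that includes these quotients and
all formal groups over fields. Both methods depend on the way in which
$\cO_S$ is built from the Lazard ring. They do not cover a general formal
group over a finite ring, or that of a general elliptic curve.

We will show that no hypothesis on $S$ is needed as long as the height
stays slightly below $2p$.

\begin{definition}
Put $n(2)=0$, $n(3)=1$, $n(5)=2$, and $n(p)=2p-9$ for primes $p\geq7$. A
formal group $(G,S)$ has \emph{small height} if its height is at most
$n(p)$ at each point of $S$ of residue characteristic $p>0$. (In
particular, $2$ is invertible on $S$.) These form a full subcategory
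$\SFG$ of $\FG$.
\end{definition}

\begin{theorem}\label{thm-main}
There is a functor $\SFG^\op\to\EPH$, written $(G,S)\mapsto h^G$, with a
natural isomorphism $\Gamma(h^G)\simeq(G,S)$. If $G$ is Landweber exact
then $h^G$ is Landweber's theory.
\end{theorem}

This will be proved in Section~\ref{sec-proof}. In the appendix we remove
the phantom ambiguity in two cases.

\begin{theorem}\label{thm-rings}
The functor of Theorem~\ref{thm-main} lifts to $\EPR$ on each of the
following full subcategories of $\SFG$:
\begin{itemize}
\item[(a)] the formal groups of small height over complete Noetherian
local rings;
\item[(b)] the formal groups, over arbitrary rings, whose height at each
point of characteristic $p>0$ is less than $(2p-2)/3$.
\end{itemize}
\end{theorem}

\begin{corollary}
Every quotient of a Lubin--Tate ring of height at most $n(p)$, with its
formal group, is realised by an even periodic ring spectrum. Elliptic
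curves with trivial Lie algebra over arbitrary $\Z[1/6]$-algebras have
functorial elliptic spectra in the sense of~\cite{AHS}. \qed
\end{corollary}

We do not know whether the functor lifts to $\EPR$ on all of $\SFG$. We
do not claim that the constant $9$ is optimal, and we prove nothing about
larger heights.

To explain the bound, put $N=2p-2$. At $p$ we can work with ring spectra
whose homotopy is concentrated in degrees divisible by $N$, and in height
$n$ the relevant modules have projective dimension at most $n$. If $n<N$,
there is no obstruction to realising modules and linear maps. This is the
range of Franke's algebraicity theorem for modules, as proved by
Patchkoria and Pstr\k{a}gowski~\cite{PP}. Products are harder, because
$X\otL Y\otL Z$ can have projective dimension $3n$. Barkan~\cite{Ba} has
proved multiplicative algebraicity theorems, which need $N$ to exceed
roughly $3n$ for modules, and $N>n^2+3n$ for the $E(n)$-local category.
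Theorem~\ref{thm-rings}(b) rests on sparseness arguments of the same
kind. Theorem~\ref{thm-main} comes within $6$ of the additive range
$n\leq 2p-3$, and there the obstruction groups are far from zero. We have
to show that the obstructions themselves vanish, and we have to pick out
one product among many, compatibly with all changes of coordinate.

There are three steps.
\begin{itemize}
\item[(1)] We construct products for torsion modules over a smooth
$\Zp$-algebra $A$ with $d$ chosen coordinates. Pull the modules back to
the Witt vectors of the perfect valuation rings over $A/p$, and filter
them there by their Postnikov towers. An $s$-fold tensor product then
behaves as though it had projective dimension $d+2s$, rather than
$s(d+1)$. Witt vectors lift to the sphere spectrum, so this estimate can
be used in topology. The result is Theorem~\ref{thm-chart}.
\item[(2)] We show that the products do not depend on the coordinates, by
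exchanging one coordinate at a time (Section~\ref{sec-change}).
\item[(3)] We descend from Morava $E$-theory to an arbitrary base, and
assemble the primes (Section~\ref{sec-proof}).
\end{itemize}
The idea of studying torsion complexes over Witt vectors by descent from
valuation rings comes from Bhatt and Scholze~\cite{BS}, who used it to
construct determinants. Step~(1) also uses Gabber's descent theorem for
perfect schemes~\cite{BST} and Lurie's spherical Witt vectors~\cite{Ell}.
Step~(2) relies on Strickland's strong realisations~\cite{St99}, and
follows~\cite{St03} in comparing two choices over a ring that carries
both of them.

\section{Preliminaries}

Until Section~\ref{subsec-global} we fix an odd prime $p$, put $N=2p-2$
and $n=n(p)$, and work $p$-locally. We use $\infty$-categories of modules
over $E_\infty$ rings, but our diagrams of modules are only claimed to
commute up to homotopy. We write $[M,M']$ for the group of homotopy
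classes of maps.

\subsection{Sparse rings}

A \emph{sparse ring} is an $E_\infty$ ring $\Lm$ with $\pi_*\Lm=R[w]$,
where $|w|=N$ and $R=\pi_0\Lm$ is torsion-free. Maps of sparse rings are
required to send $w$ to a unit multiple of $w$. We put
$\Lm_j=\tau_{\leq jN}\Lm$, and for a $\Lm$-module $M$ we call
$\rho M=R\ot_\Lm M$ the \emph{reduction} of $M$.

\begin{lemma}\label{lem-lift}
Let $P$ be a connective $E_\infty$ $\Lm$-algebra with $\rho P$ discrete,
and let $M$ and $M'$ be connective $P$-modules. Take $\Ext$ groups over
$\rho P$.
\begin{itemize}
\item[(a)] If $\Ext^q(\rho M,\rho M')=0$ for $q\geq N$, then
$\rho\colon[M,M']\to[\rho M,\rho M']$ is bijective.
\item[(b)] If these groups vanish for $q\geq2N$ and for $q<0$, then the
kernel of $\rho$ is naturally isomorphic to
$\Ext^N(\rho M,\rho M')\cdot w$.
\item[(c)] If $X$ is a connective $\rho P$-module and $\Ext^q(X,X)=0$ for
$q\geq N$, then $X$ is the reduction of a connective $P$-module.
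\end{itemize}
The same holds for sheaves of modules, and for filtered sheaves of
modules, over a sheaf $P$ of $\Lm_2$-algebras, where now
$\rho=R\ot_{\Lm_2}(-)$.
\end{lemma}
\begin{proof}
The module $M'$ is the limit of the modules $\Lm_j\ot_\Lm M'$. Thus the
fibre $\Phi$ of $\RHom(M,M')\to\RHom(\rho M,\rho M')$ is the limit of a
tower with layers $\Sigma^{jN}\RHom(\rho M,\rho M')$ for $j\geq1$. In
case~(a), $\Phi$ is $1$-connective. In case~(b), only the first layer
contributes to $\pi_0\Phi$, and $\pi_0\Phi$ injects into $[M,M']$ because
$\Ext^{-1}=0$.

For~(c), the map $\Lm_j\to\Lm_{j-1}$ is a square-zero extension by
$\Sigma^{jN}R$, and the obstruction to lifting a connective module along
it lies in $\Ext^{jN+2}(X,X)$; see~\cite[Section 16.2]{SAG}
or~\cite{PV}. We lift successively and pass to the limit. For sheaves the
towers are finite, and the fact that the usual pullback construction
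gives a lift can be checked on stalks, in each filtration degree.
\end{proof}

A \emph{model} of a discrete $\rho P$-module $X$ is a connective
$P$-module $M$ with an isomorphism $\rho M\simeq X$. It has
$\pi_*M=X[w]$. By the lemma, modules of projective dimension less than
$N$ have functorial models. Any two models of such a module are related
by a unique isomorphism that reduces to the identity, which we call the
\emph{canonical isomorphism}.

\subsection{Charts}

A \emph{chart} of dimension $d$ is a ring $A$ with a list of
\emph{coordinates} $x_1,\dots,x_d$ such that $A$ is \'etale over
$\Zp[x_1,\dots,x_d]$. It has global dimension at most $d+1$. A \emph{map
of charts} is a ring map that sends the list of coordinates injectively
into the list of coordinates. We write $\Tors(A)$ for the category of
finitely generated $A$-modules killed by a power of $p$.

Let $\bA$ be the \'etale extension of $\Sigma^\infty_+\mathbb{N}^d$ with
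$\pi_0\bA=A$~\cite[Theorem 7.5.0.6]{HA}. Let $\bA^\infty$ be its base
change to $\Sigma^\infty_+\mathbb{N}[1/p]^d$, and put
$A^\infty=\pi_0\bA^\infty$. These are functorial for maps of charts. The
ring $A^\infty/p$ is the perfection $(A/p)_\perf$. As an $\bA$-module,
$\bA^\infty$ is free on the monomials $x^\nu$ with
$\nu\in(\Z[1/p]\cap[0,1))^d$.

Given a sparse ring $\Lm$, we put $P_A=\Lm\wedge\bA$, so that
$\pi_*P_A=(R\ot A)[w]$. If $d+1<N$ and $X\in\Tors(A)$, we write $\wt X$
or $\wt X_A$ for the model of $R\ot X$ over $P_A$.

\subsection{Regular quotients}\label{subsec-LRQ}

We use~\cite[Theorem 2.6]{St99}, with the correction noted
in~\cite{St03}. Let $P$ be an $E_\infty$ ring with even homotopy in which
$2$ is invertible. Let $B_*$ be the quotient of a localisation of
$\pi_*P$ by a regular sequence, all of whose terms are non-zero-divisors.
Then there is a commutative ring object $B$ in the homotopy category of
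$P$-modules with $\pi_*B=B_*$. Moreover, for any even commutative ring
object $B'$, the ring maps $B\to B'$ biject with the $\pi_*P$-algebra
maps $B_*\to\pi_*B'$.

Let $A$ be a chart and $\al\colon A\to R$ a ring map. The elements
$x_i-\al(x_i)$ form a regular sequence of non-zero-divisors in $R\ot A$.
The quotient is an \'etale $R$-algebra, and $\al$ identifies $R$ with a
direct factor of it. We thus have a commutative ring object $\Lm_\al$
over $P_A$ with $\pi_*\Lm_\al=R[w]$, on which $A$ acts through $\al$.

\subsection{Comodules}\label{subsec-comod}

By a \emph{comodule} we mean a $BP_*BP$-comodule concentrated in degrees
divisible by $N$. The category of comodules is the ind-completion of the
subcategory of finitely presented ones, and these have resolutions by
comodules that are finitely generated and free over $BP_*$~\cite{Ho}.
They also have finite Landweber filtrations, whose quotients are
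suspensions of $BP_*/I_j$, where $I_j=(p,v_1,\dots,v_{j-1})$~\cite{La}.

For $k\geq1$, let $A_k$ be the chart $\Zp[u_1,\dots,u_{k-1}]$. Put
$u_0=p$ and $u_k=1$, and make $A_k[w^{\pm1}]$ into a Landweber exact
$BP_*$-algebra by sending $v_i$ to $u_iw^{(p^i-1)/(p-1)}$ for $i\leq k$
and to zero for $i>k$. For a comodule $X$ we put
\[ X_k=(A_k[w^{\pm1}]\ot_{BP_*}X)_0 . \]
This functor is exact and preserves tensor products. We also write $I_j$
for the ideal $(u_0,\dots,u_{j-1})$ in any $A_k$-algebra.

Let $E_k$ be the homotopy fixed points of the central subgroup
$\mu_{p-1}$ acting on the Lubin--Tate spectrum of the Honda formal group
of height $k$ over $\mathbb{F}_p$~\cite{GH}. It is an $E_\infty$ ring,
and $\pi_*E_k$ is the $I_k$-adic completion of $A_k[w^{\pm1}]$.

\begin{lemma}\label{lem-etale}
Let $1\leq k\leq n$, and let $J$ be the degree zero part of
$A_n[w^{\pm1}]\ot_{BP_*}BP_*BP\ot_{BP_*}A_k[w^{\pm1}]$. Then $J/I_k^a$ is
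ind-\'etale and faithfully flat over $(A_n/I_k^a)[1/u_k]$ for all
$a\geq1$.
\end{lemma}
\begin{proof}
When $a=1$, the extension is obtained by adjoining a root of $u_k$ of
order prime to $p$ (the ratio of the two elements $w$), and then the
coefficients of a strict isomorphism between two laws of exact height $k$
with the same $v_k$. The claim is then Lazard's theorem;
see~\cite[Section 5]{Go}. As $J$ is flat over $A_n$ by Landweber
exactness, the general case follows from the invariance of \'etale
algebras under nilpotent thickenings.
\end{proof}

\section{Complexes over valuation rings}\label{sec-val}

Let $A$ be a chart and put $U_A=\spec(A/p)$. We work with sheaves for the
cdh topology on separated schemes of finite type over $U_A$. This
topology is generated by Nisnevich covers and abstract blow-up squares.
We need the following facts.
\begin{itemize}
\item[(V1)] The $\infty$-topos of sheaves is hypercomplete. For a sheaf
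$G$ of abelian groups, $H^q(U;G)$ vanishes for $q>\dim U$ and commutes
with filtered colimits in $G$. This is due to Suslin and Voevodsky;
see~\cite[Section 2]{EHIK}.
\item[(V2)] Henselian valuation rings $V$ over $U_A$ give a conservative
family of points, the stalk of $G$ being the colimit of $G(U)$ over all
maps $\spec V\to U$~\cite{GK}.
\item[(V3)] The functor $U\mapsto R\Gamma_{\mathrm{Zar}}(U;\cO_\perf)$
satisfies cdh descent~\cite[Theorem 3.3]{BST}.
\end{itemize}
Let $\cW$ be the sheaf associated to $\spec C\mapsto\WW(C_\perf)$, where
$\WW$ denotes Witt vectors. The $p$-completion of $A^\infty$ is
$\WW((A/p)_\perf)$, so $\cW$ is a sheaf of $A^\infty$-algebras. Its stalk
at $V$ is torsion-free, and reduces modulo $p$ to $V_\perf$. For
$X\in\Tors(A)$ we put $X_\cW=\cW\otL_AX$.

\begin{lemma}\label{lem-sections}
If $X\in\Tors(A)$ and $R$ is torsion-free, then
$R\Gamma(U_A;R\ot X_\cW)=R\ot A^\infty\ot_AX$.
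\end{lemma}
\begin{proof}
By (V1) we may assume that $R=\Zp$. As $A/p$ is regular, $X$ lies in the
thick subcategory generated by $A/p$. For $X=A/p$ the claim is (V3).
\end{proof}

Let $\Omega$ be a torsion-free ring such that $\Omega/p$ is a domain. For
$f\in\Omega/p$, the module $K(f)=(\Omega/p)/f$ has a Koszul resolution
over $\Omega$, of length $1$ if $f=0$ and of length $2$ otherwise. We say
that a complex over $\Omega$ is \emph{neat} if it has a finite filtration
in the derived category whose quotients, starting with the subobject, are
$K(f_1)[k_1],K(f_2)[k_2],\dots$ with $k_1\geq k_2\geq\cdots$. Such a
filtration refines the Postnikov filtration. It keeps the same form after
extension of scalars along any map $\Omega\to\Omega'$ of such rings that
kills none of the nonzero $f_i$.

\begin{lemma}\label{lem-neat}
Let $Y$ be an integral scheme in our site, and let
$X_1,\dots,X_s\in\Tors(A)$. There is a proper birational map $Y'\to Y$,
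with $Y'$ integral, and a finite cover of $Y'$ by affine open sets
$\spec C$, such that all the complexes $\WW(C_\perf)\otL_AX_i$ are neat.
\end{lemma}
\begin{proof}
Let $V$ be a valuation ring of the function field of $Y$ that has a
centre on $Y$. It is the filtered union of the coordinate rings $C$ of
the affine neighbourhoods of its centres on the modifications of $Y$. Put
$\Omega=\varinjlim\WW(C_\perf)$, so that $\Omega/p=V_\perf$.

Every nonzero finitely generated ideal of $V_\perf$ is isomorphic to
$\Omega/p$, so $V_\perf$ is a coherent $\Omega$-module. Coherent modules
over any ring are closed under kernels, cokernels and extensions. The
homology groups $H$ of $\Omega\otL_AX_i$ are therefore coherent, and they
are killed by a power of $p$. Each $p^jH/p^{j+1}H$ is finitely presented
over the valuation ring $V_\perf$, and so is a finite sum of modules
$K(f)$. Thus $\Omega\otL_AX_i$ is neat.

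A finite diagram of perfect complexes over $\Omega$ is defined at a
finite stage of the colimit, so the complexes are already neat over some
$\WW(C_\perf)$. The Riemann--Zariski space of $Y$ is quasi-compact, so
finitely many such $C$ account for all $V$. Take $Y'$ to dominate the
corresponding modifications.
\end{proof}

The next result is the estimate on which everything depends.

\begin{proposition}\label{prop-vanish}
Let $X_1,\dots,X_s\in\Tors(A)$, let $H_i$ be a homology sheaf of
$(X_i)_\cW$, and put $H=H_1\otL_\cW\cdots\otL_\cW H_s$. For every $U$ in
the site and every sheaf $G$ of $\cW$-modules on $U$, we have
\[ \Ext^q_\cW(H|_U,G)=0\qquad\text{for }q>\dim U+2s. \]
\end{proposition}
\begin{proof}
Write $\Psi(U)=\RHom(H|_U,G|_U)$. We use induction on $d=\dim U$,
starting with the empty scheme. We may assume that $U$ is reduced. Apply
Lemma~\ref{lem-neat} to the irreducible components of $U$, and let $Y$ be
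the disjoint union of the resulting schemes. Choose a nowhere dense
closed subscheme $Z\subset U$, with preimage $Z_Y$ in $Y$, such that
$Y\to U$ is an isomorphism away from $Z$ and all the nonzero elements $f$
occurring in the neat filtrations are invertible away from $Z_Y$. Both
$Z$ and $Z_Y$ have dimension less than $d$. By descent for abstract
blow-up squares, the maps $\Psi(U)\to\Psi(Z)$ and $\Psi(Y)\to\Psi(Z_Y)$
have the same fibre $\Phi$. By induction, it suffices to show that
$H^q\Phi=0$ for $q>d+2s$.

Consider the complex $\WW(\cO_\perf)\otL_AX_i$ on the small Zariski site
of $Y$, and take its homology sheaf in the same degree as $H_i$. By
neatness, this locally has a finite free resolution of length at most
$2$. Let $H'_i$ be its derived pullback to the cdh site of $Y$. Pullback
preserves connectivity, so there is a natural map $H'_i\to H_i$. If
$\spec V\to Y$ does not factor through $Z_Y$, then none of the nonzero
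elements $f$ is killed in $V_\perf$. The neat filtration then still
refines the Postnikov filtration at $V$, and $H'_i\to H_i$ is an
isomorphism on that stalk.

Let $L$ be the cokernel of the inclusion of free abelian sheaves
$\Z[Z_Y]\to\Z[Y]$. Its stalk vanishes at every $V$ that does factor
through $Z_Y$. Writing $H'=H'_1\otL\cdots\otL H'_s$, we deduce that
$L\ot H'\simeq L\ot H|_Y$. As $\Phi=\RHom(L\ot H|_Y,G)$, we see that
$\Phi$ is the fibre of
\[ R\Gamma(Y;(H')^\vee\otL G)\to R\Gamma(Z_Y;(H')^\vee\otL G). \]
The complex $(H')^\vee\otL G$ lies in cohomological degrees $0,\dots,2s$.
By (V1) the source lies in degrees at most $d+2s$, and the target in
degrees at most $d-1+2s$. The claim follows.
\end{proof}

We now restate this in terms of filtered complexes $F=(F^a)_{a\in\Z}$.
Our filtrations are decreasing, with $F^a=F^0$ for $a\leq0$ and $F^a=0$
for $a\gg0$, and they are tensored in the usual way.

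\begin{definition}
A filtered complex $F$ over a sheaf of rings has \emph{width at most $b$}
if each $(\gr^aF)[-a]$ is connective and satisfies
$\Ext^q((\gr^aF)[-a],G)=0$ for all $q>b$ and all sheaves of modules $G$.
\end{definition}

Extension of scalars does not increase the width. Passing to the cone of
an endomorphism increases it by at most one.

\begin{lemma}\label{lem-width}
Let $F$ have width at most $b$, and let $G$ be the Postnikov filtration
$G^a=\tau_{\geq a}G^0$ of a bounded connective complex. In the filtered
derived category we have $\Ext^q(F,G)=0$ for $q>b$, and
$[F,G]=[F^0,G^0]$.
\end{lemma}
\begin{proof}
The complex $\RHom(F,G)$ is a finite extension of the complexes
$\RHom(\gr^aF,G^a)$. As $G^a$ is $a$-connective, this gives the first
claim. Similarly, the cone of $\RHom(F,G)\to\RHom(F^0,G^0)$ is an
extension of the complexes $\RHom(\gr^aF,\tau_{<a}G^0)$, and these have
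no homotopy in degrees $\geq0$.
\end{proof}

A \emph{relative chart} is a map of charts $A\to A'$ for which
$e=\dim A'-\dim A$ is $0$ or $1$. We write $\Tors(A'/A)$ for the category
of modules in $\Tors(A')$ that are finitely generated over $A$. For such
a module, $X_\cW$ is a complex over $\cW'=A'\ot_A\cW$, and we write
$\tau X$ for its Postnikov filtration.

\begin{corollary}\label{cor-width}
For $X_1,\dots,X_s\in\Tors(A'/A)$, the restriction to $U$ of
$\tau X_1\otL_{\cW'}\cdots\otL_{\cW'}\tau X_s$ has width at most
$\dim U+(2+e)s$.
\end{corollary}
\begin{proof}
Let $B$ be the $s$-th tensor power of $A'$ over $A$. It is smooth of
relative dimension $es$, so it has projective dimension at most $es$ over
$B\ot_AB$. With notation as in Proposition~\ref{prop-vanish}, we have
\[ \RHom_{\cW'}(H_1\otL_{\cW'}\cdots\otL_{\cW'}H_s,G)
   =\RHom_{B\ot_AB}(B,\RHom_\cW(H,G)), \]
and the claim follows.
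\end{proof}

\section{Basic realisation results}\label{sec-basic}

\begin{assumption}
In this section and the next we assume that $p\geq7$, so that $n+6<N$.
All charts will have dimension at most $n$.
\end{assumption}

Fix a sparse ring $\Lm$ and a relative chart $A\to A'$. Recall
from~\cite[Section 5.2]{Ell} that a perfect $\mathbb{F}_p$-algebra $C$
has a unique lift to a connective $p$-complete $E_\infty$ ring with mod
$p$ homology $C$, and that maps also lift uniquely. The integral homology
of this lift is $\WW(C)$, and the lift of $(A/p)_\perf$ is the
$p$-completion of $\bA^\infty$. By sheafifying we obtain a sheaf $\bW$ of
$\bA^\infty$-algebras with integral homology $\cW$. We put
\[ \cP=\Lm_2\wedge(\bA'\ot_\bA\bW),\qquad M^\sharp=\cP\ot_{P_{A'}}M \]
for any $P_{A'}$-module $M$. Thus $\rho\cP=R\ot\cW'$, and
$\rho\wt X^\sharp=R\ot X_\cW$ for $X\in\Tors(A'/A)$.

\begin{lemma}\label{lem-sharp}
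Let $X\in\Tors(A'/A)$, and let $M$ be a connective $P_{A'}$-module whose
reduction has projective dimension less than $3N$. Then
\[ [M^\sharp,\wt X^\sharp]=[M,\bA^\infty\ot_\bA\wt X]. \]
In particular, $[M,\wt X]$ injects into this group.
\end{lemma}
\begin{proof}
Put $M'=\bA^\infty\ot_\bA\wt X$. Applying Lemma~\ref{lem-sections} to
each of the three layers gives
$R\Gamma(U_A;\wt X^\sharp)=\Lm_2\ot_\Lm M'$. The fibre of
$M'\to\Lm_2\ot_\Lm M'$ is $3N$-connective, so it does not affect homotopy
classes of maps from $M$. Finally, $\wt X$ is a summand of $M'$.
\end{proof}

\begin{lemma}\label{lem-filtered}
For $X\in\Tors(A'/A)$ there is a filtered $\cP$-module $FX$ with
$(FX)^0=\wt X^\sharp$ and $\rho FX=R\ot\tau X$. If $F$ is any connective
filtered $\cP$-module whose reduction has width less than $N$, then
\[ [F,FX]=[\rho F^0,R\ot X_\cW]. \]
\end{lemma}
\begin{proof}
The filtered complex $R\ot\tau X$ has width at most $n+3$, so it has a
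lift $FX$ by Lemmas~\ref{lem-width} and~\ref{lem-lift}(c). Both $(FX)^0$
and $\wt X^\sharp$ reduce to $R\ot X_\cW$. By Lemma~\ref{lem-sections},
the self-$\Ext$ groups of this complex are
$\Ext^q_{A'}(X,R\ot A^\infty\ot_AX)$, which vanish for $q>n+1$.
Lemma~\ref{lem-lift}(a) now gives a unique isomorphism
$\wt X^\sharp\simeq(FX)^0$ lifting the identity. The last claim combines
Lemmas~\ref{lem-width} and~\ref{lem-lift}(a).
\end{proof}

Let $X,Y\in\Tors(A'/A)$ and put $T=X\ot_{A'}Y$. The reduction of
$FX\ot_\cP FY$ has width at most $n+6$. The obvious map $X\otL Y\to T$
therefore lifts uniquely to a filtered map
\[ FX\ot_\cP FY\to FT. \]
By Lemma~\ref{lem-sharp}, its underlying unfiltered map amounts to a map
\[ \mu_{A'/A}\colon\wt X\ot_{P_{A'}}\wt Y\to\bA^\infty\ot_\bA\wt T. \]

Given a map of charts, a map of sparse rings, and a semilinear map
$X\to X_1$, Lemma~\ref{lem-lift}(a) provides a unique semilinear lift
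$\wt X\to\wt X_1$. In what follows, naturality refers to these lifts.

\begin{lemma}\label{lem-natural}
Suppose given a commutative square from a relative chart $A\to A'$ to a
relative chart $B\to B'$, and a map of sparse rings. Let $X\to X_1$ and
$Y\to Y_1$ be semilinear maps from objects of $\Tors(A'/A)$ to objects of
$\Tors(B'/B)$. Then $\mu_{A'/A}$ and $\mu_{B'/B}$ are compatible with the
induced maps of models.
\end{lemma}
\begin{proof}
The scheme $U_B$ is an object of the site of $A$, of dimension at most
$n$, and $\cP|_{U_B}$ maps to the sheaf $\cP_1$ defined by the second set
of data. Restrict $FX$, $FY$, $FT$ and $FX\ot FY$ to $U_B$ and extend
scalars to $\cP_1$. By Corollary~\ref{cor-width}, their reductions have
width at most $n+6$. By Lemma~\ref{lem-filtered}, the given maps lift to
filtered maps from the first three objects to $FX_1$, $FY_1$ and $FT_1$,
where $T_1=X_1\ot_{B'}Y_1$. By uniqueness of unfiltered lifts, these
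refine the maps of models. The two resulting maps from the fourth object
to $FT_1$ have the same reduction, so they are equal. Now apply
Lemma~\ref{lem-sharp}.
\end{proof}

It remains to get rid of the $p$-power roots of the coordinates.

\begin{theorem}\label{thm-chart}
For every chart $A$ of dimension at most $n$ and all $X,Y\in\Tors(A)$,
there is a map
\[ \mu\colon\wt X\ot_{P_A}\wt Y\to\wt{X\ot_AY} \]
lifting the obvious one, with the following properties.
\begin{itemize}
\item[(a)] It is commutative and associative.
\item[(b)] It is natural for semilinear maps, over maps of charts and
maps of sparse rings.
\item[(c)] If $B\to A$ is a relative chart and $X,Y\in\Tors(A/B)$, then
over $U_B$ the map $\mu^\sharp$ underlies a filtered map
$FX\ot FY\to F(X\ot_AY)$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $T=X\ot_AY$. The source of $\mu_{A/A}$ is compact, so we can write
$\mu_{A/A}=\sum_\nu x^\nu\mu_\nu$ with
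$\mu_\nu\colon\wt X\ot\wt Y\to\wt T$. We claim that $\mu_\nu=0$ for
$\nu\neq0$.

Suppose first that $X$ and $Y$ have finite length, so that they are
finite sets. Choose $i$ with $\nu_i\neq0$, and put
$B=\Zp[x_j\mid j\neq i]$. Then $X,Y\in\Tors(A/B)$, so by
Lemma~\ref{lem-natural} the map $\mu_{A/A}$ factors through $\mu_{A/B}$.
The target of $\mu_{A/B}$ involves no fractional powers of $x_i$, so
$\mu_\nu=0$.

In general $\mu_\nu$ has zero reduction, so by Lemma~\ref{lem-lift}(b) it
is an element of $R\ot\Ext^N_A(X\otL Y,T)$. By naturality and the
previous case, it maps to zero in
$R\ot\Ext^N_A(X\otL Y,T/\mathfrak{m}^aT)$ for every maximal ideal
$\mathfrak{m}$ and every $a$. Without the factor $R$, these maps are
jointly injective, by the Artin--Rees lemma and Krull's intersection
theorem. All the groups are killed by a single power $p^b$, and $R/p^b$
is free over $\Z/p^b$, so the maps are jointly injective with the factor
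$R$ as well. This proves the claim.

Put $\mu=\mu_0$. Property~(b) follows from Lemma~\ref{lem-natural}. For
(c), the same lemma shows that $\mu_{A/B}$ and $\mu$ have the same image
in $\bA^\infty\ot_\bA\wt T$. The target of $\mu_{A/B}$ is a summand of
this module, so $\mu_{A/B}$ is the image of $\mu$, as required.

For~(a) we use the relative chart $A\to A$. The reduction of
$FX\ot FY\ot FZ$ has width at most $n+6<N$, so the two filtered maps from
it to $F(X\ot Y\ot Z)$ agree by Lemma~\ref{lem-filtered}. As
$3(n+1)<3N$, Lemma~\ref{lem-sharp} shows that $\mu$ is associative.
Commutativity is proved in the same way.
\end{proof}

\section{Change of chart}\label{sec-change}

For a chart $A$, a ring map $\al\colon A\to R$ and a module
$X\in\Tors(A)$, we define a $\Lm$-module
\[ \sg_\al X=\Lm_\al\ot_{P_A}\wt X,\qquad\text{so that}\qquad
   \rho\sg_\al X=R\otL_AX. \]
Combining $\mu$ with the product on $\Lm_\al$, we get commutative and
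associative products $\sg_\al X\ot_\Lm\sg_\al Y\to\sg_\al(X\ot_AY)$. We
call a family of maps \emph{multiplicative} if it commutes with the
products.

By Theorem~\ref{thm-chart}(b) and the universal property of $\Lm_\al$,
this construction commutes with extension of scalars in $\Lm$. For the
same reasons, if $A\to A'$ is a map of charts and $\al'$ extends $\al$,
then semilinear maps $X\to X'$ induce multiplicative maps
$\sg_\al X\to\sg_{\al'}X'$. We now deal with changes of coordinate that
are not maps of charts.

\begin{lemma}\label{lem-exchange}
Let $B_1$ and $B_2$ be charts of dimension $d<n$, with coordinates
$(x,z_1)$ and $(x,z_2)$, where $x$ is a list of length $d-1$. Let $D$ be
a ring in which $p$ is nilpotent, with a map $D\to\bar R$ to a quotient
ring of $R$. Suppose we have commutative squares
\[ \begin{array}{ccc}
    B_i & \xrightarrow{\ \al_i\ } & R\\
    \downarrow && \downarrow\\
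    D & \longrightarrow & \bar R
   \end{array}\qquad(i=1,2) \]
that agree on $x$, such that $B_i\to D$ is surjective and
$R\otL_{B_i}D=\bar R$. Let $X$ and $Y$ be finitely generated $D$-modules
such that $\bar R\otL_D(-)$ takes $X$, $Y$ and $T=X\ot_DY$ to discrete
modules. Then the canonical isomorphisms $\sg_{\al_2}\to\sg_{\al_1}$ for
$X$, $Y$ and $T$ are multiplicative.
\end{lemma}
\begin{proof}
The ring $B=B_1\ot_{\Zp[x]}B_2$ is a chart with coordinates
$(x,z_1,z_2)$. It has evident maps $\al\colon B\to R$ and $B\to D$, and
our modules lie in $\Tors(B/B_1)$. We have multiplicative maps
$\sg_{\al_2}\to\sg_\al$, and we will construct multiplicative maps
$\sg_\al\to\sg_{\al_1}$.

The ring $R\ot B_1$ surjects onto $R\ot D$ and onto $R$, and the pushout
of these surjections is $\bar R$. The elements $1\ot z_2\in R\ot D$ and
$\al_2(z_2)\in R$ have the same image in $\bar R$, so they have a common
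lift $g\in R\ot B_1$. The element $z_2-g$ is not a zero-divisor in
$R\ot B$, and it kills $R\ot D$. Let $Q=P_B/(z_2-g)$, with the product of
Section~\ref{subsec-LRQ}, and put $\kappa X=Q\ot_{P_B}\wt X_B$. We regard
this as a $P_{B_1}$-module, so we have products
$\kappa X\ot_{P_{B_1}}\kappa Y\to\kappa T$.

The reduction of $\kappa X$ is the cone of the zero endomorphism of
$R\ot X$, and has projective dimension at most $d+2<N$ over $R\ot B_1$.
Its projection to $\pi_0$ therefore lifts uniquely to a map
$r\colon\kappa X\to\wt X_{B_1}$. We claim that $r$ is multiplicative.

To see this, work over $U_{B_1}$. The sheaf $(\kappa X)^\sharp$ underlies
the filtered module $Q\ot_{P_B}FX$, which is the cone of an endomorphism
of $FX$. By Theorem~\ref{thm-chart}(c), the products on $\kappa$ have
filtered refinements. Now forget the action of $B$, and apply
Corollary~\ref{cor-width} to the relative chart $B_1\to B_1$. The
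reduction of $Q\ot FX$ has width at most $d+3$, so $r^\sharp$ has a
filtered refinement. The reduction of the tensor product of $Q\ot FX$ and
$Q\ot FY$ has width at most $d+6<N$. The two maps
\[ \kappa X\ot_{P_{B_1}}\kappa Y\to\wt T_{B_1} \]
that we must compare thus have filtered refinements, and they have the
same reduction. They are equal by Lemmas~\ref{lem-filtered}
and~\ref{lem-sharp}.

Next, put $Q'=\Lm_{\al_1}\ot_{P_{B_1}}Q$. This is a commutative ring
object over $P_B$, with
\[ \pi_*Q'=(R\ot_{\Zp[x,z_2]}B_2)[w]. \]
The map $\al_2$ splits off a factor $R[w]$ from this \'etale
$R[w]$-algebra. By Section~\ref{subsec-LRQ}, the corresponding factor of
$Q'$ is isomorphic to $\Lm_\al$. The inclusion $\Lm_\al\to Q'$ of this
factor respects products, so we obtain multiplicative maps
\[ \sg_{\al_2}X\to\sg_\al X\to Q'\ot_{P_B}\wt X_B
   =\Lm_{\al_1}\ot_{P_{B_1}}\kappa X\xrightarrow{\ 1\ot r\ }\sg_{\al_1}X. \]
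Every term has $\pi_0=\bar R\ot_DX$, and every map induces the identity
on this. The composite is therefore the canonical isomorphism.
\end{proof}

Now let $1\leq k\leq n$. Consider an $E_\infty$ algebra over
$E_n\wedge E_k$ whose homotopy $R[w^{\pm1}]$ is flat over $\pi_*E_n$,
with $R$ henselian along $I_k$, and let $\Lm$ be its connective cover. We
have maps $\al\colon A_n\to R$ and $\beta\colon A_k\to R$, which extend
to a map from the ring $J$ of Lemma~\ref{lem-etale}. Let $X$ be a
finitely presented comodule killed by $I_k^a$. The coaction identifies
$J\ot_{A_n}X_n$ with $J\ot_{A_k}X_k$. By Landweber exactness,
$\sg_\al X_n$ and $\sg_\beta X_k$ are thus models of the same $R$-module.

\begin{proposition}\label{prop-local}
The canonical isomorphisms $\sg_\al X_n\simeq\sg_\beta X_k$ are
multiplicative.
\end{proposition}
\begin{proof}
Fix two comodules $X$ and $Y$ as above. Write $u_1,\dots,u_{n-1}$ for the
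coordinates of $A_n$, and $y_1,\dots,y_{k-1}$ for those of $A_k$. As
$v_i$ is invariant modulo $I_i$, in $J$ we have equations
\[ y_i=e_iu_i+\sum_{0\leq j<i}c_{ij}u_j\qquad(0<i<k) \tag{$*$} \]
with $e_i$ invertible. By Lemma~\ref{lem-etale} there is an \'etale
$A_n/I_k^a$-algebra $D$, mapping to $J/I_k^a$, over which the units $e_i$
and the elements $c_{ij}$ are defined. We use $(*)$ to make $D$ an
$A_k$-algebra. After enlarging $D$, we may assume that the
identifications of $X_n$ with $X_k$ and of $Y_n$ with $Y_k$ are also
defined over $D$. Write $X_D$ and $Y_D$ for the resulting $D$-modules.

Lift $D$ to an \'etale $A_n$-algebra $B$ with $B/I_k^a=D$. Lift the $e_i$
and $c_{ij}$ to $B$, and define $y_i\in B$ by $(*)$. For $0\leq j<k$,
consider the list
\[ x^{(j)}=(y_1,\dots,y_j,u_{j+1},\dots,u_{n-1}). \]
Its Jacobian determinant with respect to $u$ is congruent to
$e_1\cdots e_j$ modulo $I_k$. We can invert these determinants and the
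$e_i$ without changing $D$. Each list $x^{(j)}$ then makes $B$ into a
chart $B^{(j)}$.

As $R$ is henselian, the map $B\to D\to R/I_k^a$ has a unique lift
$\al^{(j)}\colon B\to R$ that sends $x^{(j)}$ to
$(\beta y_1,\dots,\beta y_j,\al u_{j+1},\dots,\al u_{n-1})$. By $(*)$,
the prime $p$ and the first $k-1$ coordinates form a regular sequence
generating $I_k$, both in $B$ and in $R$. It follows that
$R\otL_BD=R/I_k^a$ for each $\al^{(j)}$. Taking $j=0$, we see that
$(R/I_k^a)\otL_DX_D=R\otL_{A_n}X_n$ is discrete, and similarly for $Y$
and $X\ot Y$.

Lemma~\ref{lem-exchange} now applies to each pair $B^{(j-1)},B^{(j)}$.
Moreover, $A_n\to B^{(0)}$ and $A_k\to B^{(k-1)}$ are maps of charts,
along which $\al^{(0)}$ restricts to $\al$ and $\al^{(k-1)}$ restricts to
$\beta$. All the canonical isomorphisms in the chain
\[ \sg_\al X_n\simeq\sg_{\al^{(0)}}X_D\simeq\cdots\simeq
   \sg_{\al^{(k-1)}}X_D\simeq\sg_\beta X_k \]
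are therefore multiplicative.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

\subsection{Descent data}

We again allow $p$ to be any odd prime. Put $E=E_n$ and
$\Lm=\tau_{\geq0}E$, so that $R=\Z_p[\![u_1,\dots,u_{n-1}]\!]$. For a
finitely presented comodule $X$, let $\sg X$ be the model of
$R\ot_{A_n}X_n$ over $\Lm$. This is an additive functor, with values in
finite $\Lm$-modules.

Put $\Lm'=\tau_{\geq0}(E\wedge E)$ and $R'=\pi_0\Lm'$. There are two ways
to extend $\sg X$ to $\Lm'$. By means of the coaction, they are models of
the same $R'$-module, which has projective dimension at most $n$. We
write $\psi_X$ for the canonical isomorphism between them. By uniqueness
it is natural, and satisfies the cocycle condition over
$\tau_{\geq0}(E\wedge E\wedge E)$.

\begin{proposition}\label{prop-descent}
The functor $\sg$, with values in the homotopy category of $\Lm$-modules,
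has a lax symmetric monoidal structure that lifts the obvious one and for
which $\psi$ is multiplicative.
\end{proposition}
\begin{proof}
If $p$ is $3$ or $5$ then $3n<N$, and everything follows from
Lemma~\ref{lem-lift}(a). We therefore assume that $p\geq7$.

If $X$ is killed by a power of $p$ then $\sg X=\sg_\al X_n$, where $\al$
is the inclusion of $A_n$ in $R$, so we already have products. For a
finite $\Lm$-module $M$ and a finitely presented comodule $T$, we have
\[ [M,\sg T]=\varprojlim_a\,[M,\sg(T/p^a)]. \]
Indeed, this holds when $M$ is a suspension of $\Lm$, and both sides are
exact in $M$ because the groups are finitely generated over $R$, and thus
compact. We define the product for general $X$ and $Y$ as the limit of
the products for $X/p^a$ and $Y/p^a$. It is natural, commutative and
associative. We have $\sg(BP_*)=\Lm$, and the unit axiom holds by
Lemma~\ref{lem-lift}(a).

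Now put $T=X\ot Y$ and $Q=\Ext^N_{A_n}(X_n\otL Y_n,T_n)$. By
Lemma~\ref{lem-lift}(b), the failure of $\psi$ to be multiplicative is an
element $\delta\in R'\ot_{A_n}Q$. For $1\leq k\leq n$, put
\[ Q(k,a)=\Ext^N_{A_n}(X_n\otL Y_n,T_n/I_k^aT_n)[1/u_k]. \]
We claim that $Q\to\bigoplus_kQ(k,a)$ is injective for large $a$.
Resolving $X$ and $Y$ by finitely generated free comodules, we see that
$Q$ comes from a finitely presented comodule. It is $p$-power torsion,
because $X_n[1/p]$ and $Y_n[1/p]$ are free. By the Landweber filtration,
its associated primes are among $I_1,\dots,I_n$. By the Artin--Rees lemma
there is a constant $c$ such that, after localising at $I_k$, the kernel
of $Q\to Q(k,a)$ lies in $I_k^{a-c}Q$. For large $a$ this localised
kernel has no $I_k$-torsion, again by Artin--Rees. The intersection of
the kernels thus has no associated primes, which proves the claim.

As $R'$ is flat over $A_n$, it suffices to show that $\delta$ maps to
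zero in each $R'\ot Q(k,a)$. Let $\Lm''$ be the connective cover of the
ind-\'etale extension of $E\wedge E\wedge E_k$ whose $\pi_0$ is the
henselisation $R''$ along $I_k$. By Lemma~\ref{lem-etale}, the ring
$R''/I_k^a$ is faithfully flat over $(R'/I_k^a)[1/u_k]$, so we may work
in $R''\ot Q(k,a)$ instead. By naturality, the image of $\delta$ there is
pulled back from the analogous class for $X/I_k^aX$ and $Y/I_k^aY$ over
$\Lm''$. Proposition~\ref{prop-local} says that the products coming from
the two copies of $E$ both agree with the product coming from $E_k$. That
class is therefore zero.
\end{proof}

\subsection{The construction at one prime}\label{subsec-local}

For a finitely presented comodule $X$ and a spectrum $W$, put
\[ H(X,W)=\pi_*\bigl((E\ot_\Lm\sg X)\wedge W\bigr). \]
As $E_*E$ is flat over $E_*$, the isomorphism $\psi_X$ makes this an
$E_*E$-comodule. It is a homology theory in $W$, and we have
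$H(X,S^0)=E_*\ot_{BP_*}X$ and $H(BP_*,W)=E_*W$ as comodules. By
Proposition~\ref{prop-descent}, there are commutative, associative and
unital maps of comodules
\[ H(X,W)\ot_{E_*}H(Y,W')\to H(X\ot Y,W\wedge W'). \]
We extend $H$ to all comodules $X$ by taking filtered colimits. All the
stated properties are retained.

Let $C_*$ be a commutative $BP_*$-algebra, concentrated in degrees
divisible by $N$, with $I_{n+1}C_*=C_*$. Then $X_C=BP_*BP\ot_{BP_*}C_*$
is a commutative algebra in comodules. It is functorial for graded ring
maps equipped with a strict isomorphism of formal group laws. The ring
$C'_*=E_*\ot_{BP_*}X_C$ is flat over $C_*$ by Landweber exactness. It is
faithfully flat, because $E_*$ has points of all heights $0,\dots,n$, and
formal groups of equal height over an algebraically closed field are
isomorphic. As $C'_*\ot_{C_*}C'_*=E_*E\ot_{E_*}C'_*$, a $C'_*$-module in
$E_*E$-comodules is the same thing as a descent datum for $C_*\to C'_*$.

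In particular, $H(X_C,W)$ descends to a $C_*$-module $h^C_*(W)$.
Faithfully flat descent is exact and preserves sums and tensor products.
Thus $h^C$ is a homology theory with a commutative, associative and
unital product. Its coefficient ring is $C_*$, and it is functorial in
the same sense as $X_C$. The pairing of $H(X_C,S^0)$ with $H(BP_*,W)$
descends to a multiplicative transformation
\[ \theta\colon C_*\ot_{BP_*}BP_*W\to h^C_*(W). \]
This is natural in $W$ and $C_*$, and is the identity when $W=S^0$.

\subsection{Assembling the primes}\label{subsec-global}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $(G,S)$ have small height, and let $D_*$ be the even graded ring with
$D_{2j}=\omega_G^{\ot j}$. A coordinate on $G$ gives a graded formal
group law over $D_*$. Changes of coordinate, and morphisms in $\FG$, give
strict isomorphisms. The functor $W\mapsto D_*\ot_{MU_*}MU_*W$ therefore
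depends only on $(G,S)$, and does so functorially.

For each odd $p$, choose a $p$-typical coordinate over $D_*\ot\Zp$, and
let $C_*$ be the part of this ring in degrees divisible by $2p-2$. The
law, and all strict isomorphisms between $p$-typical laws, are defined
over $C_*$. The height condition says that $I_{n(p)+1}C_*=C_*$. Put
\[ h_p(W)=(D_*\ot\Zp)\ot_{C_*}h^C_*(W). \]
This is a multiplicative homology theory, because $D_*\ot\Zp$ is free
over $C_*$. For $p=2$ the ring $D_*\ot\Z_{(2)}$ is rational, and we let
$h_2$ be ordinary homology with these coefficients. Each $h_p$ is
functorial in $(G,S)$.

For finite $W$, put $\Pi(W)=\prod_ph_p(W)$ and
$h_\Q(W)=D_*\ot H_*(W;\Q)$. There is a multiplicative map
$h_\Q(W)\to\Pi(S^0)\ot H_*(W;\Q)=\Pi(W)\ot\Q$, and we define
\[ h^G(W)=\Pi(W)\times_{\Pi(W)\ot\Q}h_\Q(W). \]
We claim that $\Pi(W)\oplus h_\Q(W)\to\Pi(W)\ot\Q$ is surjective, or
equivalently that $h_\Q(W)$ surjects onto the torsion group
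$\Pi(W)\ot\Q/\Z$. This can be checked on each primary component. The
$p$-primary component is $h_p(W)\ot\Q/\Z$, which is a quotient of
$h_p(W)\ot\Q=h_\Q(W)$. The claim follows, and shows that $h^G$ is exact.
It thus extends by filtered colimits to a multiplicative homology theory
on all spectra. The map $D_*\to\prod_p(D_*\ot\Zp)$ is injective with
rational cokernel, so the coefficient ring of $h^G$ is $D_*$.

The maps $\theta$ assemble to a natural multiplicative transformation
\[ \theta\colon D_*\ot_{MU_*}MU_*W\to h^G_*(W), \]
which is the identity on coefficients. By induction on cells, it is an
isomorphism for finite spectra with only even cells. Applying this to the
duals of $\CP^j_+$ and $(\CP^j\times\CP^j)_+$ gives a natural isomorphism
$\Gamma(h^G)\simeq(G,S)$. If $G$ is Landweber exact then $\theta$ is a
map of homology theories, and so is an isomorphism.
\end{proof}

\appendix
\section{Phantom maps}

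Here we prove Theorem~\ref{thm-rings}. By~\cite{Ad}, our homology
theories are represented by spectra. Their products and morphisms are
represented by maps, which are unique up to phantoms.

\begin{proof}[Proof of (a)]
Suppose that $\cO_S$ is complete, Noetherian and local. For finite $W$,
the $\cO_S$-module $(h^G)^0(W)$ is finitely generated, and so is linearly
compact. Cofiltered limits of such modules are exact. Taking the limit
over all finite spectra mapping to a given spectrum thus defines a
cohomology theory on all spectra. Its representing spectrum also
represents $h^G$, and by construction it receives no nonzero phantom
maps. The products and morphisms therefore lift uniquely, and the lifts
satisfy all the required identities.
\end{proof}

\begin{proof}[Proof of (b)]
Fix an odd prime, and let $m$ be the largest integer with $3m<N$; note
that $m\leq n$. Let $C_*$ be as in Section~\ref{subsec-local}, with
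$I_{m+1}C_*=C_*$, and let $K$ represent $h^C$. This theory vanishes on
$E$-acyclic spectra, so $K$ is $E$-local by the smash product
theorem~\cite{Ra}. As $E$ is a filtered colimit of finite spectra with
even cells~\cite[Section 2]{HS99}, the map $\theta$ identifies $E_*K$
with $C'_*$.

For a finitely presented comodule $X$ we have
\[ \Ext^*_{E_*E}(E_*\ot_{BP_*}X,C'_*)=\Ext^*_{BP_*}(X,C_*). \]
This holds by faithfully flat descent when $X$ is free over $BP_*$, and
follows in general by taking a resolution. For $X=BP_*/I_j$, the right
hand side is computed by a Koszul complex, which has length at most $m$
if $j\leq m$ and is acyclic otherwise. Every $E_*E$-comodule is a union
of finitely generated ones, and these have Landweber
filtrations~\cite{HS05}. By Baer's criterion, $C'_*$ has injective
dimension at most $m$. The same Koszul complexes show that
$\Tor_i^{E_*}(C'_*,M)=0$ for $i>m$ and all $E_*E$-comodules $M$.

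By the K\"unneth spectral sequence, for $s\leq3$ the groups
$E_*(K^{\wedge s})$ lie in degrees congruent to $0,\dots,2m$ modulo $N$.
Let $K_1$ be another spectrum of the same kind. An injective resolution
of $E_*K_1$ of length $m$, concentrated in degrees divisible by $N$,
gives a finite Adams tower for $K_1$. A map $K^{\wedge s}\to K_1$ of
filtration $t$ is detected on the part of $E_*(K^{\wedge s})$ in degrees
congruent to $-t$. For $0<t\leq m$ this part is zero, because $3m<N$. A
map that is zero in $E$-homology is therefore null, and in particular
there are no nonzero phantom maps. This makes $K$ a commutative ring
spectrum, functorially in $C_*$.

Now let $(G,S)$ be as in~(b). As $D_*\ot\Zp$ is finite and free over
$C_*$, the functor $(D_*\ot\Zp)\ot_{C_*}K^*(-)$ is a multiplicative
cohomology theory on all spectra. It gives a functorial ring spectrum
$K_p$ representing $h_p$. The rational theories $h_2$ and $h_\Q$ are
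likewise represented by ring spectra $K_2$ and $K_\Q$. Let $K^G$ be the
homotopy pullback of
\[ \prod_pK_p\longrightarrow\Bigl(\prod_pK_p\Bigr)_\Q\longleftarrow K_\Q. \]
This represents $h^G$. The middle term is rational and even. For any $W$
with even rational homology, $[W,K^G]$ is therefore the pullback of the
three corresponding groups of maps. Applying this to the smash powers of
the spectra $K^G$ gives the ring structures and their functoriality.
\end{proof}

\end{document}
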